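\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Bir}{\mathrm{Bir}}
\newcommand{\gen}{\mathrm{gen}}

\begin{document}

\title{On weak approximation for a Calabi--Yau threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Beauville's rigid Calabi--Yau threefold, in a natural model over $\QQ$, satisfies weak approximation. The proof is dynamical: we construct two birational reflections of the threefold and show that, together with $\SL_3(\ZZ)$, they generate a group whose orbits through generic adelic points are all dense.
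\end{abstract}

\maketitle

\section{Introduction}\label{sIntroduction}

Let $W$ be a smooth projective geometrically integral variety over a number field $k$, with $W(k)\neq\emptyset$. One says that $W$ satisfies \emph{weak approximation} if $W(k)$ is dense in $\prod_{v\in S}W(k_v)$ for every finite set $S$ of places of $k$. If this holds for all $S$ disjoint from some fixed finite set, one speaks of \emph{weak weak approximation}. Both properties are birational invariants, and rational varieties have them. The weaker one already implies the Hilbert property, i.e.\ that $W(k)$ is not thin, see \cite[Sect.~3.5]{Ser92}. It also forces $W$ to be geometrically simply connected, see \cite{Har00}.

Most of what is known concerns rationally connected varieties, see the survey \cite{Wit18}. The next case to consider is that of simply connected varieties with trivial canonical class. These are not uniruled, so their rational points cannot be obtained from a parametrization. For K3 surfaces, Skorobogatov conjectured that the rational points are dense in the Brauer--Manin set. Swinnerton-Dyer \cite{SD13} proved $2$-adic density for certain diagonal quartics, and Pannekoek \cite{Pan13} proved $p$-adic density for certain Kummer surfaces. The Hilbert property was established for the Fermat quartic by Corvaja and Zannier \cite{CZ17}, and for further non-rational varieties by Demeio \cite{Dem20}. Over function fields of characteristic $2$, Valloni \cite{Val26} recently treated weak approximation on a constant K3 surface, using rational varieties that dominate it.

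For Calabi--Yau threefolds, by which we always mean simply connected ones, there are results on Zariski density, e.g.\ \cite{BHPT18}. As far as we know, it has been open whether any Calabi--Yau threefold over a number field satisfies weak approximation, or even weak weak approximation. In this article we show that one of the best known examples does.

Let $E$ be the elliptic curve over $\QQ$ with affine equations
\[
x_0+x_1+x_2=0,\qquad x_0x_1x_2=1,
\]
and let $\mu_3$ act on $E$ by scaling the coordinates. We denote by $Z$ the blow-up of the diagonal quotient $E^3/\mu_3$ in its $27$ singular points. This is the rigid Calabi--Yau threefold of \cite{Bea83}. We prove the following.

\begin{theorem}\label{tMAIN}
Let $Z$ be the threefold over $\QQ$ just defined.
\begin{itemize}
\item[(1)] {[See Theorem \ref{tWA}]} The set $Z(\QQ)$ is dense in $\prod_v Z(\QQ_v)$, the product being taken over all places of $\QQ$. In particular, $Z$ has the Hilbert property.
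\item[(2)] {[See Theorem \ref{tMinimal}]} There is a subgroup $\Gamma\subset\Bir(Z)$, generated by $\SL_3(\ZZ)$ and two involutions, with the following property. If no component of $x\in\prod_vZ(\QQ_v)$ lies on a proper subvariety defined over $\QQ$, then $\Gamma x$ is dense in $\prod_vZ(\QQ_v)$.
\item[(3)] {[See Corollary \ref{cTwists}]} Given, at finitely many places, a cubic twist of $E$ and three local points on it, there is a cubic twist of $E$ over $\QQ$ with three independent rational points approximating these data.
\end{itemize}
\end{theorem}

The idea of deducing density or approximation from the action of a large group is familiar from the work of Bogomolov and Tschinkel \cite{BT00} on K3 surfaces and of Bourgain, Gamburd and Sarnak \cite{BGS16} on the Markoff surface. The action of $\SL_3(\ZZ)$ on $Z$ was used by Oguiso and Truong \cite{OT15} to construct primitive automorphisms. From \cite{Pan13} we take the idea of lifting $p$-adic points to twists of the abelian variety and exploiting that the resulting groups have few topological generators.

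In our case that idea shows that the $\SL_3(\ZZ)$-translates of one rational surface $D\subset Z$ are dense in $Z(\QQ_p)$ for each single prime $p$. For several primes at once it is insufficient, because the congruence conditions which they impose on a matrix can contradict each other. On one of the exceptional planes $F\subset Z$ the situation is reversed. There $\SL_3(\ZZ)$ acts on the $p$-adic points through $\SL_3(\ZZ_p)$, hence independently at different primes, but no translate of $F$ reaches any other point of $Z$. The main geometric observation is that $F$ and $D$ are interchanged by birational involutions of $Z$, so that both properties can be used together.

\smallskip

\noindent\textbf{Conventions.} Varieties, subvarieties and rational maps are defined over $\QQ$ unless another field is named, and $\Bir(Z)$ is the group of birational self-maps over $\QQ$. Sets of local points carry the $v$-adic topology. We write $\widehat\ZZ=\prod_\ell\ZZ_\ell$.

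\section{Preliminaries}\label{sPreliminaries}

Birational maps do not act on all local points, so we single out a set on which they do.

\begin{definition}\label{dGeneric}
Let $W$ be a geometrically integral variety and $v$ a place of $\QQ$. A point of $W(\QQ_v)$ is \emph{generic} if it lies on no proper closed subvariety of $W$ defined over $\QQ$. We write $W_v^\gen$ for the subspace of generic points, and $W_S^\gen=\prod_{v\in S}W_v^\gen$ for a finite set of places $S$. For $S=\emptyset$ this is a single point.
\end{definition}

If $W$ is smooth, then $W_v^\gen$ is dense in $W(\QQ_v)$ by Baire's theorem. Dominant rational maps are defined at generic points and take them to generic points. In particular, $\Bir(W)$ acts on $W_S^\gen$ by homeomorphisms.

Let $F$ and $D$ be geometrically integral divisors on a smooth $W$. We say that $f\in\Bir(W)$ \emph{carries $F$ to $D$} if it identifies the corresponding valuations of $\QQ(W)$. Then $f$ is an isomorphism between Zariski open neighbourhoods of the generic points of $F$ and $D$. Hence it is a local isomorphism at every point of $F_v^\gen$, and it maps $F_v^\gen$ onto $D_v^\gen$.

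Our birational maps will come from the following standard construction.

\begin{lemma}\label{lReflection}
Let $Y$ be a K3 surface over a field $L$ of characteristic $0$, and let $C_1,C_2,C_3,A,B\subset Y$ be smooth rational curves defined over $L$. Suppose that $C_i\cdot C_j=1$ for $i\neq j$, and that
\[
A\cdot C_1=B\cdot C_2=1,\qquad A\cdot C_2=A\cdot C_3=B\cdot C_1=B\cdot C_3=0 .
\]
Then there is an involution of $Y$ over $L$ which interchanges $A$ and $B$, interchanges $C_1$ and $C_2$, and preserves $C_3$.
\end{lemma}

\begin{proof}
The divisor $C=C_1+C_2+C_3$ satisfies $C\cdot C_i=0$, so it is nef with $C^2=0$. Its class is primitive because $C\cdot A=1$. Therefore $|C|$ is a base point free pencil whose general member is a smooth curve of genus one, see \cite[Ch.~2, Prop.~3.10]{Huy16}. The curves $A$ and $B$ are sections of the associated fibration. The reflection $P\mapsto A+B-P$ of the generic fibre is a birational involution of $Y$ over $L$, and it is biregular since $Y$ is a K3 surface. It preserves the fibre $C$ and interchanges $A$ and $B$. Hence it interchanges the components of $C$ met by these sections, and preserves the third one.
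\end{proof}

We also need two facts about $p$-adic points. For an elliptic curve $E'$ over $\QQ_p$, the group $A=E'(\QQ_p)$ has an open subgroup isomorphic to $\ZZ_p$, see \cite[Prop.~VII.6.3]{Sil09}. Thus $A=\prod_\ell A_\ell$, where $A_\ell$ is a finite $\ell$-group for $\ell\neq p$, and $A_p$ is the product of $\ZZ_p$ and a finite $p$-group. The group $\SL_n(\widehat\ZZ)=\prod_\ell\SL_n(\ZZ_\ell)$ acts continuously on $A^n$, the factor $\SL_n(\ZZ_\ell)$ acting through $A_\ell^n$.

\begin{lemma}\label{lLocalGroups}
Let $A=E'(\QQ_p)$. If $p=2$, assume that $A$ has at most one point of order $2$.
\begin{itemize}
\item[(a)] The $\SL_3(\widehat\ZZ)$-orbit of any element of $A^3$ contains an element whose third coordinate is zero.
\item[(b)] Let $n\geq2$. The orbit of a non-torsion element of $A^n$ under an open subgroup of $\SL_n(\ZZ_p)$ is open in $A^n$.
\end{itemize}
\end{lemma}

\begin{proof}
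Each $A_\ell$ is generated by two elements over $\ZZ_\ell$. For $\ell\neq p$ this holds because $A_\ell$ is a finite subgroup of an elliptic curve. For $\ell=p$ it holds because the torsion subgroup of $A_p$ is cyclic: for odd $p$ by the Weil pairing, as $\QQ_p$ contains no primitive $p$-th root of unity, and for $p=2$ by assumption. Hence every submodule of $A_\ell$ is generated by two elements as well. By Nakayama's lemma, among any three elements of $A_\ell$ one is a $\ZZ_\ell$-linear combination of the other two. This relation is the last row of a matrix in $\SL_3(\ZZ_\ell)$. Doing this for all $\ell$ gives (a).

For (b), write $A=\ZZ_p\times A_{\mathrm{tors}}$. A small open subgroup of $\SL_n(\ZZ_p)$ acts trivially on $A_{\mathrm{tors}}^n$. Its orbits in $\ZZ_p^n\setminus\{0\}$ are open, because the compact group $\SL_n(\ZZ_p)$ acts transitively on each of the open sets $p^j\ZZ_p^n\setminus p^{j+1}\ZZ_p^n$.
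\end{proof}

\section{Geometry of the threefold}\label{sGeometry}

For $\delta\neq0$ let $E_\delta$ be the plane cubic
\[
x_0+x_1+x_2=0,\qquad x_0x_1x_2=\delta w^3,
\]
so that $E=E_1$. We usually put $w=1$. As origin $O$ we take the point with $w=x_0=0$. The group $\mu_3$ acts by $x\mapsto\zeta x$. Its fixed points are the three points at infinity, so it acts by group automorphisms. The involution interchanging $x_1$ and $x_2$ fixes $O$, and therefore equals $-1$. Consequently the points of order $2$ are given by
\begin{equation}\label{eTwoTorsion}
x_1=x_2,\qquad -2x_1^3=\delta .
\end{equation}
Since $\QQ_2$ has no nontrivial cube root of unity, Lemma \ref{lLocalGroups} applies to $E_\delta(\QQ_p)$ for all $\delta$ and $p$. We also see that $E(\RR)$ has exactly one point of order $2$, so it is a circle.

Let $\widetilde{E^3}$ be the blow-up of $E^3$ in the $27$ fixed points of $\mu_3$. Then $Z=\widetilde{E^3}/\mu_3$. It is smooth, projective and simply connected, with trivial canonical bundle, see \cite{Bea83}. The group
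\[
G=\SL_3(\ZZ)
\]
acts on $E^3$, commutes with $\mu_3$, and hence acts biregularly on $Z$. Two surfaces in $Z$ will be important.

\begin{itemize}
\item The exceptional plane $F\simeq\PP^2$ over $(O,O,O)$. The function $u=1/x_1$ is a local parameter at $O$, and its three copies give coordinates $(u_1:u_2:u_3)$ on $F$. The group $G$ preserves $F$ and acts on it in the standard linear way.
\item The image $D$ of the strict transform of $\{(P_1,P_2,P_3)\mid P_3=P_1\}$. It is a smooth surface, birational to $E^2/\mu_3$, which meets $F$ in the line $u_3=u_1$.
\end{itemize}

Write $x,y,z$ for the coordinate triples on the three factors of $E^3$. The fibres of the map $(x,y,z)\mapsto(x:y:z)$ on the affine part are the $\mu_3$-orbits. So $Z$ is birational to the intersection $X$ of two cubics in $\PP^5$ given by
\begin{equation}\label{eX}
\sum x_i=\sum y_i=\sum z_i=0,\qquad x_0x_1x_2=y_0y_1y_2=z_0z_1z_2 .
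\end{equation}
Under this map $D$ corresponds to the surface $z=x$.

\begin{lemma}\label{lPlane}
The plane $\Pi=\{x_0=y_0=z_0=0\}\subset X$ defines the same valuation of $\QQ(Z)$ as $F$, and the induced map $F\dashrightarrow\Pi$ is
\[
(x_1:y_1:z_1)=(u_1^{-1}:u_2^{-1}:u_3^{-1}).
\]
\end{lemma}

\begin{proof}
At $O$ the functions $x_1=1/u$ and $x_2$ have simple poles, and $x_0=1/(x_1x_2)$ vanishes. Hence $F$ is mapped birationally to $\Pi$ by the stated formula. The variety $X$ is smooth at the points of $\Pi$ with $x_1y_1z_1\neq0$. So the local ring of $X$ along $\Pi$ is a discrete valuation ring dominated by that of $Z$ along $F$, and the two coincide.
\end{proof}

Finally, we describe the local points of the complement $Z^\circ$ of the $27$ exceptional planes. For $\delta\in\QQ^*$, the isomorphism $x\mapsto\delta^{-1/3}x$ from $E_\delta$ to $E$ is well defined up to $\mu_3$. It induces a $G$-equivariant dominant map
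\[
\pi_\delta\colon E_\delta^3\dashrightarrow Z
\]
over $\QQ$, which is a morphism to $Z^\circ$ away from the fixed points of $\mu_3$. These morphisms are the twists of the $\mu_3$-torsor $\pi_1$. Choose a finite set $\Delta_v\subset\QQ^*$ of representatives for $H^1(\QQ_v,\mu_3)=\QQ_v^*/\QQ_v^{*3}$, with $\Delta_\infty=\{1\}$. Then every point of $Z^\circ(\QQ_v)$ lifts to $E_\delta(\QQ_v)^3$ for some $\delta\in\Delta_v$. If the point is generic, no coordinate of a lift is torsion.

\section{A triangle of rational curves}\label{sTriangle}

We now construct the birational maps which do not come from $E^3$.

\begin{proposition}\label{pReflections}
There are involutions $\sigma_0,\sigma_\infty\in\Bir(Z)$ with the following properties.
\begin{itemize}
\item[(1)] Each of them carries $F$ to $D$. In particular, $D$ is rational over $\QQ$.
\item[(2)] The composite $\psi=\sigma_\infty\circ\sigma_0$ carries $F$ to itself, and its restriction to $F$ is the Cremona map $(u_1:u_2:u_3)\mapsto(u_1:u_2:u_3')$, where
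\begin{equation}\label{ePsi}
\frac{u_3'-u_1}{u_3'-u_2}=\frac{u_1^2}{u_2^2}\cdot\frac{u_3-u_1}{u_3-u_2}.
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
\textbf{Step 1.} We first exhibit a pencil of K3 surfaces. Consider the rational functions
\[
m=x_1/y_2,\qquad r=x_0/y_0
\]
on $X$. The equation $x_0x_1x_2=y_0y_1y_2$ gives $y_1=mrx_2$. The linear equations give $x_0+x_2=m(y_0+y_1)$, that is, $(r-m)y_0=(m^2r-1)x_2$. We normalise the homogeneous coordinates by $x_2=r-m$ and obtain
\begin{equation}\label{eParam}
\begin{aligned}
x=x(r)&=\big(r(m^2r-1),\; m(1-mr^2),\; r-m\big),\\
y=y(r)&=\big(m^2r-1,\; mr(r-m),\; 1-mr^2\big).
\end{aligned}
\end{equation}
Conversely, both triples have sum $0$ and product
\[
\delta(r)=m\,r\,(r-m)(m^2r-1)(1-mr^2).
\]
Put $L=\QQ(m)$. Then $\QQ(Z)$ is the function field of the surface
\[
Y\colon\quad z_0+z_1+z_2=0,\qquad z_0z_1z_2=\delta(r)\,w^3
\]
over $L$. Here we regard $\delta$ as a section of $\mathcal{O}(6)$ on the $r$-line $\PP^1_L$, and $Y$ as a family of plane cubics in the projective completion of the vector bundle $\mathcal{O}(2)^{\oplus2}$. The section $\delta$ has the six simple zeros $0,\infty,m,m^{-2},\pm m^{-1/2}$. Therefore $Y$ is smooth, and its singular fibres are six triples of concurrent lines. Thus $Y\to\PP^1_L$ is a relatively minimal elliptic surface with a section and with Euler number $24$, so $Y$ is a K3 surface.

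\smallskip

\textbf{Step 2.} We consider the following smooth rational curves on $Y$, all defined over $L$:
\begin{align*}
C_1&\colon\ r=m^{-2},\ z_0=0, & A&\colon\ w=z_0=0,\\
C_2&\colon\ z=x(r), & B_0&\colon\ r=0,\ z_0=0,\\
C_3&\colon\ z=y(r), & B_\infty&\colon\ r=\infty,\ z_2=0 .
\end{align*}
The curves $A,C_2,C_3$ are sections, and $C_1,B_0,B_\infty$ are lines in singular fibres. The entries in \eqref{eParam} have degree at most $2$ in $r$, so $C_2$ and $C_3$ lie in the affine part $w\neq0$ and are disjoint from $A$. Clearly $A\cdot C_1=1$, and $C_1$ is disjoint from $B_0$ and $B_\infty$. The next table lists the values of the two sections on the relevant fibres. Here $c=1-m^{-3}$, and the value at $\infty$ is the coefficient of $r^2$.

\begin{center}
\begin{tabular}{c|ccc}
 & $r=m^{-2}$ & $r=0$ & $r=\infty$\\ \hline
$x(r)$ & $(0,mc,-mc)$ & $(0,m,-m)$ & $(m^2,-m^2,0)$\\
$y(r)$ & $(0,-c,c)$ & $(-1,0,1)$ & $(0,m,-m)$
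\end{tabular}
\end{center}

The first column shows that $C_2$ and $C_3$ meet $C_1$ once each, in different points. The other columns show that $B_0$ and $B_\infty$ meet $C_2$ once and miss $C_3$. Finally,
\[
x_0-y_0=(r-1)(m^2r-1),\qquad x_2-y_2=(r-1)(mr+m+1).
\]
The only common zero of these two sections of $\mathcal{O}(2)$ is the simple zero $r=1$. Hence $C_2\cdot C_3=1$, and $C_1,C_2,C_3$ form a triangle.

So Lemma \ref{lReflection} applies with $B=B_0$ and with $B=B_\infty$. Let $\sigma_0$ and $\sigma_\infty$ be the resulting involutions of $Y$. As $L(Y)=\QQ(Z)$, they are elements of $\Bir(Z)$.

\smallskip

\textbf{Step 3.} The valuation defined by $C_2$ has centre $\{z=x\}$ on $X$, so it is that of $D$. Along $C_1$ the coordinates $x_0,y_0,z_0$ vanish, while $x_1/y_1=-m$ and $z_1/y_1$ remain algebraically independent over $\QQ$. So the valuation defined by $C_1$ has centre $\Pi$, and by Lemma \ref{lPlane} it is that of $F$. This proves (1).

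By the same lemma, $C_1$ is the generic member of the pencil of lines $u_2=-mu_1$ in $F$. Its points of intersection with $C_2$, $C_3$ and $A$ are $u_3=u_1$, $u_3=u_2$ and $u_3=0$, respectively. We use the coordinates
\[
\theta=\frac{u_2}{u_1}\cdot\frac{u_3-u_1}{u_3-u_2}\quad\text{on }C_1,\qquad
\vartheta=\frac{r-m^{-2}}{r-1}\quad\text{on }C_2 .
\]
Both vanish at $C_1\cap C_2$ and have their pole on $C_3$. Moreover, $\theta=1$ on $A$, while $\vartheta=m^{-2}$ on $B_0$ and $\vartheta=1$ on $B_\infty$. Each of our involutions restricts to an isomorphism $C_1\to C_2$ which fixes $C_1\cap C_2$, takes $C_1\cap C_3$ to $C_2\cap C_3$, and takes $C_1\cap A$ to $C_2\cap B$. This isomorphism is therefore $\vartheta=m^{-2}\theta$ for $\sigma_0$, and $\vartheta=\theta$ for $\sigma_\infty$. Hence $\psi$ fixes $m$ and multiplies $\theta$ by $m^{-2}=u_1^2/u_2^2$, which is (2).
\end{proof}

\begin{remark}\label{rContraction}
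The only feature of \eqref{ePsi} that we will use is that $\psi|_F$ contracts a line. At a point $(0:u_2:u_3)$ with $u_2\neq0$ and $u_3\neq u_2$, the right hand side is regular and vanishes. So $\psi|_F$ is defined there, with value $o=(0:1:0)$.
\end{remark}

From now on, $\Gamma\subset\Bir(Z)$ is the group generated by $G$, $\sigma_0$ and $\sigma_\infty$.

\section{The action on local points}\label{sDynamics}

\subsection{The approach}\label{ssApproach}

We want to show that a nonempty closed $\Gamma$-invariant subset $M\subset Z_S^\gen$ is all of $Z_S^\gen$. We add one place at a time. So let $S=S'\sqcup\{v\}$, and let $\overline M$ be the closure of $M$ in $Z_{S'}^\gen\times Z(\QQ_v)$. For any $x\in Z(\QQ_v)$, generic or not, we define the \emph{slice}
\[
M^x=\{y\in Z_{S'}^\gen\mid (y,x)\in\overline M\}.
\]
It is a closed subset of $Z_{S'}^\gen$. If $x$ is generic, it is the fibre of $M$ over $x$. (In this section $x$ and $y$ denote points rather than coordinates.)

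\begin{lemma}\label{lSlices}
The slices have the following properties.
\begin{itemize}
\item[(a)] If $\gamma\in\Gamma$ is a local isomorphism at $x$, then $M^{\gamma x}=\gamma M^x$.
\item[(b)] If $x_n\to x$ and $N\subset M^{x_n}$ for all $n$, then $N\subset M^x$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $\gamma$ is an isomorphism between Zariski open subsets $U\ni x$ and $U'$. Then it induces a homeomorphism $Z_{S'}^\gen\times U(\QQ_v)\to Z_{S'}^\gen\times U'(\QQ_v)$ which maps $M$ onto $M$, and therefore respects closures. This gives (a). Part (b) holds because $\overline M$ is closed.
\end{proof}

For a prime $v=p$ the argument has three steps.

\smallskip

\noindent\textbf{Step 1.} Using only $G$, we show that every generic $p$-adic point can be moved, in the limit, to a generic point of $D$.

\smallskip

\noindent\textbf{Step 2.} We show that the slices over all points of $F(\QQ_p)$ are equal to one set $N$. Congruence subgroups of $G$ make the slices locally constant along $F$, and the contracted line of Remark \ref{rContraction} makes them constant.

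\smallskip

\noindent\textbf{Step 3.} The reflections transport this information from $F$ to $D$, and Step 1 spreads it to all generic points. We find that $N$ is nonempty and $\Gamma$-invariant, and that it lies in every fibre of $M$. Induction then applies to $N$.

\subsection{Dynamics of the linear group}\label{ssLinear}

The group $G$ is dense in $\widehat G=\SL_3(\widehat\ZZ)$. Let $p$ be a prime and $x\in Z^\circ(\QQ_p)\cup F(\QQ_p)$. Then the orbit map $g\mapsto gx$ extends continuously from $G$ to $\widehat G$, and this defines an action of $\widehat G$. On $Z^\circ(\QQ_p)$ it is induced by the actions on the groups $E_\delta(\QQ_p)^3$. On $F(\QQ_p)=\PP^2(\QQ_p)$ it is the linear action of the factor $\SL_3(\ZZ_p)$.

Let $S$ be a finite set of primes and $p\in S$. The finitely many groups $E_\delta(\QQ_q)$ with $q\in S\setminus\{p\}$ and $\delta\in\Delta_q$ have finite $p$-primary components. So we can fix an open subgroup
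\[
K_p\subset\SL_3(\ZZ_p)\subset\widehat G
\]
which acts trivially on all these $E_\delta(\QQ_q)^3$, and hence on $Z^\circ(\QQ_q)$ for all $q\in S\setminus\{p\}$.

\begin{proposition}\label{pEscape}
Let $S$ be a finite set of primes, $p\in S$ and $(x_q)\in Z_S^\gen$. There is a $g\in\widehat G$ such that $gx_p\in D_p^\gen$ and $gx_q\in Z_q^\gen$ for all $q\in S\setminus\{p\}$.
\end{proposition}

\begin{proof}
Lift each $x_q$ to a point $\tilde x_q\in E_{\delta_q}(\QQ_q)^3$ with $\delta_q\in\Delta_q$. These points are not torsion, and neither are their translates under $\widehat G$. By Lemma \ref{lLocalGroups} (a) there is a $g\in\widehat G$ with $g\tilde x_p=(P,Q,O)$. By part (b) of that lemma, the $\SL_2(\ZZ_p)$-orbit of $(P,Q)$ is open, so we may assume that $(P,Q)$ is a generic point of $E_{\delta_p}^2$. After multiplying $g$ by an elementary matrix we have $g\tilde x_p=(P,Q,P)$, and then $gx_p\in D_p^\gen$.

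For $q\neq p$ the orbit $K_q\,g\tilde x_q$ is open, again by Lemma \ref{lLocalGroups} (b). So there is an $h_q\in K_q$ such that $h_qg\tilde x_q$ is generic. Since $h_q$ acts trivially at the other primes of $S$, the element $\big(\prod_{q\neq p}h_q\big)g$ has the required properties.
\end{proof}

\subsection{Dynamics on the exceptional plane}\label{ssPlane}

\begin{proposition}\label{pConstant}
Let $S=S'\sqcup\{p\}$ be a finite set of primes, and let $M\subset Z_S^\gen$ be closed and $\Gamma$-invariant. There is a $\Gamma$-invariant closed subset $N\subset Z_{S'}^\gen$ such that
\[
M^x=N\qquad\text{for all }x\in F(\QQ_p)\cup D_p^\gen .
\]
\end{proposition}

\begin{proof}
We first show that $x\mapsto M^x$ is locally constant on $F(\QQ_p)$. Let $x\in F(\QQ_p)$, $y\in M^x$ and $h\in K_p$. Choose $g_n\in G$ converging to $h$ in $\widehat G$. Then $(g_ny,g_nx)\in\overline M$ by Lemma \ref{lSlices} (a), and these points converge to $(y,hx)$. Hence $M^x\subset M^{hx}$, and equality follows by using $h^{-1}$. The orbits of $K_p$ on $\PP^2(\QQ_p)$ are open, which proves local constancy.

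Next, let $x=(0:u_2:u_3)\in F(\QQ_p)$ with $u_2\neq0$ and $u_3\neq u_2$. Choose $x'\in F_p^\gen$ close to $x$. By Remark \ref{rContraction}, the point $\psi x'\in F_p^\gen$ is close to $o$. As $\psi$ carries $F$ to itself, it is a local isomorphism of $Z$ at $x'$. For $x'$ close enough to $x$ we therefore get
\[
M^x=M^{x'}=\psi^{-1}M^{\psi x'}=\psi^{-1}M^{o}.
\]
The right hand side does not depend on $x$. By local constancy, the slice is constant on all $\QQ_p$-points of the line $u_1=0$. Now $G$ acts transitively on the lines in $F$ defined over $\QQ$. So by Lemma \ref{lSlices} (a) the slice is constant along each such line. Any two points of $F(\QQ)$ lie on one of them, and $F(\QQ)$ is dense in $F(\QQ_p)$. Thus $M^x$ equals one and the same closed set $N$ for all $x\in F(\QQ_p)$. Since $G$ preserves $F$, the set $N$ is $G$-invariant.

Finally, let $\sigma$ be $\sigma_0$ or $\sigma_\infty$. It carries $F$ to $D$, so Lemma \ref{lSlices} (a) gives $M^d=\sigma N$ for all $d\in D_p^\gen$. The surface $D$ is smooth, so there is a sequence in $D_p^\gen$ converging to a $\QQ_p$-point of the line $D\cap F$. Lemma \ref{lSlices} (b) yields $\sigma N\subset N$. Because $\sigma$ is an involution, $\sigma N=N$. This proves both the invariance of $N$ under $\Gamma$ and the assertion about $D_p^\gen$.
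\end{proof}

\subsection{Determination of the orbit closures}\label{ssClosures}

\begin{theorem}\label{tMinimal}
Let $S$ be a finite set of places of $\QQ$. Every nonempty closed $\Gamma$-invariant subset $M\subset Z_S^\gen$ equals $Z_S^\gen$. Hence the $\Gamma$-orbit of every point of $Z_S^\gen$ is dense in $\prod_{v\in S}Z(\QQ_v)$.
\end{theorem}

\begin{proof}
Suppose first that $S$ consists of primes. We argue by induction on $|S|$, the case $S=\emptyset$ being trivial. Write $S=S'\sqcup\{p\}$, and let $N$ be as in Proposition \ref{pConstant}.

Pick $(y,x)\in M$. By Proposition \ref{pEscape} there is a $g\in\widehat G$ with $gx\in D_p^\gen$ and $gy\in Z_{S'}^\gen$. Approximating $g$ by elements of $G$, we see that $(gy,gx)\in\overline M$. So $gy\in M^{gx}=N$, and $N$ is not empty. By the induction hypothesis, $N=Z_{S'}^\gen$.

Now let $x\in Z_p^\gen$ be arbitrary. By Proposition \ref{pEscape} we can write $x=gd$ with $g\in\widehat G$ and $d\in D_p^\gen$. Choose $g_n\in G$ converging to $g$. Then $g_nd\to x$ and $M^{g_nd}=g_nN=N$. By Lemma \ref{lSlices} (b) we have $M^x\supset N=Z_{S'}^\gen$. Hence $M=Z_S^\gen$.

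It remains to treat $S=S'\sqcup\{\infty\}$. Let $x=\pi_1(P_1,P_2,P_3)$, where $P_1,P_2,P_3\in E(\RR)$ are non-torsion points. Let $x'$ be obtained by replacing one coordinate $P_j$ with another non-torsion point $P_j'$, and pick $i\neq j$. Since $E(\RR)$ is a circle, there are integers $a_n$, divisible by $n!$, with $P_j+a_nP_i\to P_j'$. The corresponding elementary matrices $g_n\in G$ tend to $1$ in $\widehat G$. So for $y\in M^x$ we have $(g_ny,g_nx)\to(y,x')$. Therefore $M^x\subset M^{x'}$, and equality holds by symmetry. Changing the three coordinates in turn, we find that all points of $Z_\infty^\gen$ have the same slice $N$. Thus $M=N\times Z_\infty^\gen$, where $N$ is closed, nonempty and $\Gamma$-invariant. By the first part, $N=Z_{S'}^\gen$.
\end{proof}

\section{Rational points}\label{sRationalPoints}

Rational points are not generic, and they may lie in the indeterminacy loci of elements of $\Gamma$. We deal with this by approximating from within every dense open subset.

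\begin{theorem}\label{tWA}
For every finite set $S$ of places, $Z(\QQ)$ is dense in $\prod_{v\in S}Z(\QQ_v)$.
\end{theorem}

\begin{proof}
We may assume $S\neq\emptyset$. Let $M$ be the set of points of $Z_S^\gen$ which lie in the closure of $U(\QQ)$ for every dense Zariski open subset $U\subset Z$. It is closed in $Z_S^\gen$. It is also $\Gamma$-invariant: given $\gamma$ and $U$, there is a dense open $U'$ on which $\gamma$ is a morphism to $U$, and $U'(\QQ_v)$ contains $Z_v^\gen$. Since $Z_S^\gen$ is dense in $\prod_{v\in S}Z(\QQ_v)$, it suffices by Theorem \ref{tMinimal} to show that $M\neq\emptyset$.

For $a\in\ZZ$, let $D_a\subset Z$ be the surface obtained from $\{P_3=aP_1\}\subset E^3$. The $D_a$ are pairwise distinct $G$-translates of $D$. By Proposition \ref{pReflections} they are rational over $\QQ$, so their dense open subsets satisfy weak approximation.

Choose generic points $(P_v,Q_v)$ of $E^2$ for $v\in S$, and write $P=(P_v)$, $Q=(Q_v)$. Let $C$ be the closure of $\ZZ P$ in $\prod_{v\in S}E(\QQ_v)$. It is a compact group whose projection to each factor is infinite, so the fibres of these projections have Haar measure zero. For each $v$ there are only countably many $R_v\in E(\QQ_v)$ for which $(P_v,Q_v,R_v)$ is not generic in $E^3$, namely those algebraic over $\QQ(P_v,Q_v)$. So there is an $R\in C$ with
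\[
x=\pi_1(P,Q,R)\in Z_S^\gen .
\]
As $C$ has no isolated points, $R=\lim a_nP$ for pairwise distinct integers $a_n$. Then $x$ is the limit of the points $x_n=\pi_1(P,Q,a_nP)\in(D_{a_n})_S^\gen$.

A given dense open subset $U\subset Z$ meets all but finitely many of the divisors $D_{a_n}$. If it meets $D_{a_n}$, then $x_n$ lies in the closure of $(D_{a_n}\cap U)(\QQ)$. Hence $x$ lies in the closure of $U(\QQ)$, and $x\in M$.
\end{proof}

\begin{corollary}\label{cTwists}
Let $S$ be a finite set of places. For each $v\in S$, let $\delta_v\in\QQ_v^*$ and three affine points of $E_{\delta_v}(\QQ_v)$ be given. Then there are $\delta\in\QQ^*$ and $\ZZ$-linearly independent points $P_1,P_2,P_3\in E_\delta(\QQ)$ such that, for all $v\in S$, the number $\delta$ and the coordinates of the $P_j$ are arbitrarily close to the given ones.
\end{corollary}

\begin{proof}
Such data are the points of the affine cone over \eqref{eX} with $x_0x_1x_2\neq0$. This is a smooth variety birational to $Z\times\PP^1$, so it satisfies weak approximation. To obtain independence, we impose conditions at four more primes.

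At a prime $q_0\equiv1\pmod 3$ outside $S$, we require that $\delta/2$ is not a cube. By \eqref{eTwoTorsion}, $E_\delta(\QQ)$ then has no point of order $2$. Next take three primes $q_1,q_2,q_3\geq11$ outside $S$ with $q_j\equiv2\pmod3$. The group $E(\FF_{q_j})$ has order $q_j+1$, so it has a subgroup $H_j$ of index $2$, and both cosets contain affine points. We require that $\delta\equiv1\pmod{q_j}$, and that $P_i$ reduces into $H_j$ exactly when $i\neq j$. Then $P_1,P_2,P_3$ are linearly independent in $E_\delta(\QQ)/2E_\delta(\QQ)$. As there is no $2$-torsion, they are independent over $\ZZ$.
\end{proof}

\begin{remark}\label{rOtherFields}
The argument does not decide whether $Z$ satisfies weak approximation over every number field. Over a proper extension $k_v$ of $\QQ_p$, the group $E_\delta(k_v)$ may need more than two generators, and $\SL_3(\ZZ_p)$ is no longer transitive on $\PP^2(k_v)$. So both Proposition \ref{pEscape} and Proposition \ref{pConstant} would need new input. The choice of the $\QQ$-form matters as well, since the curves used in Section \ref{sTriangle} have to be defined over $\QQ(m)$.
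\end{remark}

\begin{thebibliography}{BHPT18}

\bibitem[Bea83]{Bea83} A.~Beauville, \emph{Some remarks on K\"ahler manifolds with $c_1=0$}, in: Classification of algebraic and analytic manifolds (Katata, 1982), Progr. Math. 39, Birkh\"auser, 1983.

\bibitem[BHPT18]{BHPT18} F.~Bogomolov, L.~H.~Halle, F.~Pazuki and S.~Tanimoto, \emph{Abelian Calabi--Yau threefolds: N\'eron models and rational points}, Math. Res. Lett. 25 (2018).

\bibitem[BT00]{BT00} F.~Bogomolov and Yu.~Tschinkel, \emph{Density of rational points on elliptic K3 surfaces}, Asian J. Math. 4 (2000).

\bibitem[BGS16]{BGS16} J.~Bourgain, A.~Gamburd and P.~Sarnak, \emph{Markoff triples and strong approximation}, C. R. Math. Acad. Sci. Paris 354 (2016).

\bibitem[CZ17]{CZ17} P.~Corvaja and U.~Zannier, \emph{On the Hilbert property and the fundamental group of algebraic varieties}, Math. Z. 286 (2017).

\bibitem[Dem20]{Dem20} J.~L.~Demeio, \emph{Non-rational varieties with the Hilbert property}, Int. J. Number Theory 16 (2020).

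\bibitem[Har00]{Har00} D.~Harari, \emph{Weak approximation and non-abelian fundamental groups}, Ann. Sci. \'Ecole Norm. Sup. (4) 33 (2000).

\bibitem[Huy16]{Huy16} D.~Huybrechts, \emph{Lectures on K3 surfaces}, Cambridge Stud. Adv. Math. 158, Cambridge University Press, 2016.

\bibitem[OT15]{OT15} K.~Oguiso and T.~T.~Truong, \emph{Explicit examples of rational and Calabi--Yau threefolds with primitive automorphisms of positive entropy}, J. Math. Sci. Univ. Tokyo 22 (2015).

\bibitem[Pan13]{Pan13} R.~Pannekoek, \emph{Topological aspects of rational points on K3 surfaces}, Ph.D. thesis, Universiteit Leiden, 2013.

\bibitem[Ser92]{Ser92} J.-P.~Serre, \emph{Topics in Galois theory}, Jones and Bartlett, 1992.

\bibitem[Sil09]{Sil09} J.~H.~Silverman, \emph{The arithmetic of elliptic curves}, 2nd ed., Grad. Texts in Math. 106, Springer, 2009.

\bibitem[SD13]{SD13} P.~Swinnerton-Dyer, \emph{Density of rational points on certain surfaces}, Algebra Number Theory 7 (2013).

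\bibitem[Val26]{Val26} D.~Valloni, \emph{The Brauer--Manin obstruction to weak approximation on a constant K3 surface}, preprint (2026), arXiv:2611.33908.

\bibitem[Wit18]{Wit18} O.~Wittenberg, \emph{Rational points and zero-cycles on rationally connected varieties over number fields}, in: Algebraic geometry: Salt Lake City 2015, Proc. Sympos. Pure Math. 97.2, Amer. Math. Soc., 2018.

\end{thebibliography}

\end{document}
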